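\documentclass[runningheads]{llncs}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{times}

\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Regional templates and the size of binary space partitions in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Regional templates and binary space partitions}
\institute{}
\maketitle

\begin{abstract}
A binary space partition (BSP) separates $n$ disjoint objects by cutting space recursively with hyperplanes. For axis-parallel boxes, the order of its worst-case size has long been known in dimensions two and three. In high dimension $d$, the known upper bounds have an exponent linear in $d$, while the known lower bounds are at most quadratic. We prove that the exponent is $\Theta(\sqrt d)$. Any $n$ disjoint boxes have an axis-parallel BSP of size at most $n^{2\sqrt d}$, and some require size $\Omega(n^{\sqrt d/12})$ even if arbitrary hyperplanes are allowed. For axis-parallel BSPs of boxes that fill space, we determine the exponent up to a factor $O(\log^2 d)$. Both lower bounds are obtained by repeating one fixed arrangement of labelled regions, which resembles those in the rules of regional tile grammars.
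\end{abstract}

\section{Introduction}\label{sec:intro}

Recursive cutting by hyperplanes is one of the oldest ways of organizing a geometric scene. It underlies hidden-surface removal, solid modelling and regression trees. Its cost comes from the objects that are split, whose fragments have to be handled on both sides of a cut. Paterson and Yao \cite{PY90,PY92} began the study of how large a \emph{binary space partition} (BSP) of $n$ disjoint objects must be. For axis-parallel boxes they proved that the worst case is $\Theta(n)$ in the plane and $\Theta(n^{3/2})$ in three dimensions. For $(d-1)$-simplices in $\RR^d$, $d\ge3$, they gave the upper bound $O(n^{d-1})$, which is attained for $d=3$ by a construction related to Chazelle's polyhedron \cite{Chazelle}.

In higher dimension the problem has remained wide open; see the survey \cite{Toth}. Dumitrescu, Mitchell and Sharir \cite{DMS} proved the bound $O(n^{d/(d-k)})$ for $k$-dimensional boxes. They showed that it is tight for disjoint boxes when $k<d/2$, and obtained $\Theta(n^{5/3})$ for disjoint rectangles in $\RR^4$. For $n$ boxes that fill a box, Hershberger, Suri and T\'oth \cite{HST} proved the upper bound $O(n^{(d+1)/3})$. Their lower bound, for axis-parallel cuts, has an exponent that tends to $(1+\sqrt5)/2$ as $d$ grows. So, for boxes of large dimension, all these upper bounds have an exponent linear in $d$. On the other side, to the best of our knowledge, no superquadratic lower bound was known for disjoint boxes or simplices in any fixed dimension.

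We show that the true exponent for boxes is neither bounded nor linear: it has order $\sqrt d$. First, we prove the upper bound $n^{2\sqrt d}$, using only axis-parallel cuts. Second, we prove the lower bound $\Omega(n^{\sqrt d/12})$ for arbitrary cuts. Third, we show that boxes that fill space can still force the exponent $\Omega(\sqrt d/\log^2 d)$ on axis-parallel cuts.

Our lower-bound constructions resemble the \emph{regional tile grammars} of Pradella, Cherubini and Crespi Reghizzi \cite{PCC}. A rule of such a grammar is a fixed arrangement of rectangles with distinct labels, and it describes pictures of every size. The older Kolam grammars are the special case in which the arrangement is obtained by straight cuts. Since a rule has a bounded number of regions, it can be placed on a picture in only polynomially many ways. We use a fixed arrangement, called a \emph{template}, in a similar manner. We repeat it $m$ times along every axis and let a region run on wherever it spans the template. The number of boxes is then a polynomial in $m$ of small degree, whereas the number of cells needed to separate them has large degree.

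Good templates come from query complexity, where they appear as unambiguous DNFs. Such formulas have been studied by Savick\'y \cite{Savicky}, G\"o\"os, Pitassi and Watson \cite{GPW}, Ambainis, Kokainis and Kothari \cite{AKK}, and Balodis et al.\ \cite{BBGJK}, and they were recently applied to picture languages in \cite{CRTV}. The template of Lemma~\ref{lem:race} is, as we recall it, the construction of Pabbaraju \cite{Pabbaraju}, and we claim no credit for it. The template of Lemma~\ref{lem:notes} combines the pointers of \cite{GPW} with a recursion in the style of \cite{AKK}. We give full proofs of both. A different question about straight cuts, in which split objects are discarded, is studied in \cite{BKKK,GRR}.

Section~\ref{sec:def} fixes the terminology, and Section~\ref{sec:upper} proves the upper bound. Templates are introduced in Section~\ref{sec:templates}, with examples, and are then used for the two lower bounds. Section~\ref{sec:comparison} draws consequences for other kinds of objects and for picture grammars. A summary ends the paper.

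\section{Basic definitions}\label{sec:def}

We write $[k]=\{1,\dots,k\}$. Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $d$ when the expression is a function of $n$. They are absolute when it is a function of $d$ alone.

\begin{definition}
A \emph{box} in $\RR^d$ is a product of $d$ closed bounded intervals of positive length. A \emph{packing} is a finite nonempty set of boxes with pairwise disjoint interiors. A packing is a \emph{subdivision} if its union is a box. A set \emph{meets} a box if it intersects the interior of the box.
\end{definition}

\begin{definition}
A \emph{BSP} of a packing is a finite binary tree whose nodes are nonempty open convex sets, called \emph{cells}, such that:
\begin{enumerate}
\item the root is $\RR^d$;
\item the children of a cell are the two parts into which some hyperplane splits it;
\item every leaf meets at most one box.
\end{enumerate}
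Its \emph{size} is the number of leaves. It is a \emph{guillotine} BSP if all its hyperplanes have the form $x_c=\tau$.
\end{definition}

Size is sometimes measured by the number of fragments of the boxes. The minimum is the same under both conventions. Indeed, a cut with no box on one side can be omitted, and when no such cut is left, every leaf holds exactly one fragment.

\begin{definition}
Among all packings of at most $n$ boxes in $\RR^d$, let $B_d(n)$ be the largest value of the minimum size of a BSP. Let $G_d(n)$ be the same quantity for guillotine BSPs. Let $S_d(n)$ be the same quantity for guillotine BSPs of subdivisions.
\end{definition}

Both $B_d(n)$ and $S_d(n)$ are at most $G_d(n)$.

The last definition carries a notion of \cite{PCC} to $d$ dimensions.

\begin{definition}
A \emph{picture} is a $d$-dimensional array of symbols. It is \emph{regional} if, for every symbol that occurs in it, the pixels holding that symbol form a box. These boxes are its \emph{regions}.
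\end{definition}

Thus a regional picture is a subdivision with integer coordinates, in which every box has its own label.

\section{Guillotine partitions}\label{sec:upper}

Smith and Wormald \cite{SW} showed that some axis-parallel hyperplane leaves about $n/(2d)$ boxes of a packing entirely on each side. Recursion on that cut gives an exponent of order $d$. We do better by accepting unbalanced cuts, in which a small gain on one side is compensated by a large gain on the other.

Write $[l_c(B),r_c(B)]$ for the side of a box $B$ in direction $c$, and define
\[
B\prec_c B' \iff r_c(B)\le l_c(B').
\]
These relations are analogous to the horizontal and vertical adjacency relations of \cite{PCC}, but they also compare distant boxes. Any two boxes of a packing are comparable under at least one of them.

\begin{lemma}\label{lem:cut}
Let $d\ge3$ and $\alpha=2\sqrt d$. For every packing of $n\ge2$ boxes in $\RR^d$ there are a hyperplane $x_c=\tau$ and integers $i,j\ge1$ such that at least $i$ boxes lie in $\{x_c\le\tau\}$, at least $j$ boxes lie in $\{x_c\ge\tau\}$, and
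\begin{equation}\label{eq:cut}
(1-i/n)^\alpha+(1-j/n)^\alpha\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Some relation $\prec_c$ contains at least $n(n-1)/(2d)$ ordered pairs. Fix such a $c$. List the values $r_c(B)$ as $r_1\le\dots\le r_n$, and the values $l_c(B)$ as $l_1\ge\dots\ge l_n$. The set
\[
Y=\{(i,j)\in[n]^2 \mid r_i\le l_j\}
\]
has as many elements as $\prec_c$, and it contains $(1,1)$. For $(i,j)\in Y$, the hyperplane $x_c=r_i$ has at least $i$ boxes on its lower side and at least $j$ on its upper side. It remains to find a pair in $Y$ that satisfies (\ref{eq:cut}).

If $n\le5$, the pair $(1,1)$ does, because $2(4/5)^{2\sqrt3}<1$.

Let $n\ge6$, and suppose that every pair in $Y$ violates (\ref{eq:cut}). Since $1-x\le e^{-x}$, the point $(\alpha i/n,\alpha j/n)$ then belongs to
\[
W=\{(u,v)\in[0,\infty)^2 \mid e^{-u}+e^{-v}>1\}
\]
for every $(i,j)\in Y$. So does the whole square of side $\alpha/n$ that has this point as its upper right corner. These squares have disjoint interiors, and their total area is at least
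\[
\frac{\alpha^2}{n^2}\cdot\frac{n(n-1)}{2d}=\frac{2(n-1)}{n}\ge\frac53 .
\]
But the area of $W$ is
\[
\int_0^\infty-\ln(1-e^{-u})\,du=\sum_{k\ge1}\frac1{k^2}=\frac{\pi^2}{6}<\frac53,
\]
a contradiction. \qed
\end{proof}

\begin{theorem}\label{th:upper}
$G_d(n)\le n^{2\sqrt d}$ for all $d\ge3$ and $n\ge1$.
\end{theorem}

\begin{proof}
We show by induction that a cell meeting $n\ge1$ boxes can be completed to a guillotine subtree with at most $n^\alpha$ leaves. For $n=1$ the cell is a leaf. For $n\ge2$, apply Lemma~\ref{lem:cut} to the boxes that meet the cell. Each of the two parts meets at least one box. The lower part meets at most $n-j$ boxes, and the upper part at most $n-i$. By induction and (\ref{eq:cut}), the number of leaves is at most $(n-j)^\alpha+(n-i)^\alpha\le n^\alpha$. \qed
\end{proof}

The proof is constructive: each cut is found by sorting the endpoints in every direction, and it contains a facet of one of the boxes.

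\section{Regional templates}\label{sec:templates}

We now define the finite arrangements from which all our lower bounds are generated.

\begin{definition}
Let $\Sigma$ be a finite alphabet. A \emph{subcube} of $\Sigma^d$ is the set of words obtained by fixing the symbols at some coordinates and leaving the others free. A \emph{template} is a set $T$ of pairwise disjoint subcubes. Its \emph{width} is the largest number of coordinates fixed by one of them. It is \emph{complete} if its subcubes cover $\Sigma^d$.
\end{definition}

If every word is labelled by the subcube that contains it, a complete template becomes a regional picture of side $|\Sigma|$. In each direction, a region either is one pixel thick or spans the picture.

\begin{definition}
A \emph{ruler} of order $m$ assigns to each symbol at most $m$ closed subintervals of $[0,m]$. All these intervals have positive length and pairwise disjoint interiors. The \emph{expansion} of $T$ along the ruler contains, for every subcube in $T$, all the boxes $I_1\times\dots\times I_d$ such that:
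\begin{itemize}
\item $I_c$ is an interval of the symbol $s$, if the subcube fixes coordinate $c$ to $s$;
\item $I_c=[0,m]$, if coordinate $c$ is free.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:expansion}
The expansion of a template $T$ of width $w$ is a packing of at most $|T|\,m^w$ boxes. If the intervals of the ruler are pairwise disjoint, so are the boxes. If $T$ is complete and the intervals cover $[0,m]$, the expansion is a subdivision of $[0,m]^d$.
\end{proposition}

\begin{proof}
Each subcube contributes at most $m^w$ boxes. Two disjoint subcubes fix some common coordinate to different symbols. Hence any two boxes, whether they come from the same subcube or not, use different intervals of the ruler in some direction. For the last claim, take $x\in[0,m]^d$ and choose for each $c$ an interval containing $x_c$. The symbols of these intervals form a word. The subcube containing this word contributes a box containing $x$. \qed
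\end{proof}

Both of the following examples will be used again. A star denotes a free coordinate.

\begin{example}\label{ex:rods}
\emph{Three families of rods.} The subcubes
\[
0\,1\,{*},\qquad {*}\,0\,1,\qquad 1\,{*}\,0
\]
form a template of width $2$ in $\{0,1\}^3$. They cover all words except $000$ and $111$. An expansion consists of three interlaced families of rods, as in the lower bound of \cite{PY92}.
\end{example}

\begin{example}\label{ex:maj}
\emph{Weighted majority} \cite{Savicky}. Put a first coordinate, fixed to $0$ or to $1$, in front of each subcube of Example~\ref{ex:rods}, and add the subcubes ${*}\,0\,0\,0$ and ${*}\,1\,1\,1$. The result is a complete template of width $3$ in $\{0,1\}^4$. Let $f(x)=1$ if $2x_1+x_2+x_3+x_4\ge3$, and $f(x)=0$ otherwise. This function is constant on each of the eight subcubes.
\end{example}

\subsection{Packings and arbitrary cuts}\label{sec:packings}

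In this subsection $\Sigma=\{0,1\}$, and every subcube fixes at least one coordinate to $1$. The symbol $1$ will receive very thin intervals. This is what makes oblique cuts useless.

\begin{definition}
A set $Z$ of coordinates \emph{blocks} a template if every subcube of the template fixes some coordinate of $Z$ to $1$. The \emph{blocking number} is the least size of such a set.
\end{definition}

We begin with a geometric lemma. It says that a convex set of large volume is wide in many coordinate directions at once, and is not extremely thin in any direction. We use John's theorem \cite{John}: every convex body in $\RR^d$ contains an ellipsoid with at least $d^{-d}$ times its volume. For a point $p$, we write $p_I$ for its restriction to the coordinates in $I$.

\begin{lemma}\label{lem:convex}
For every $d$ there is a constant $\gamma$ with the following property. Let $m\ge1$ and $1\le h\le d$. Let $K\subseteq(0,m)^d$ be open and convex, with $\vol K\ge\gamma m^{d-h}$. Then there are a set $I$ of $d-h+1$ coordinates and a point $o$ such that, for every $y\in\RR^I$ with $\|y-o_I\|_\infty\le1$, some point $p$ satisfies
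\[
p_I=y \qquad\text{and}\qquad p+[-m^{-d},m^{-d}]^d\subseteq K .
\]
\end{lemma}

\begin{proof}
Put $R=2^{d+1}d$, $\gamma=(2d)^{2d}R^d$ and $e=d-h+1$. Apply John's theorem to the closure of $K$, and shrink the ellipsoid by a factor $2$ about its centre. This gives a closed ellipsoid $E\subseteq K$ with $\vol E\ge(2d)^{-d}\vol K$. Let $o$ be its centre and $s_1\ge\dots\ge s_d$ its semi-axes. We have $\vol E\le2^ds_1\cdots s_d$, so
\[
s_1\cdots s_d\ge(4d)^{-d}\gamma\, m^{d-h}=d^dR^dm^{d-h}.
\]
Moreover, every $s_i$ is at most $dm$. Dividing by the first $d-h$ factors gives $s_e^h\ge s_e\cdots s_d\ge R^d$, and hence $s_e\ge R$. Dividing by the first $d-1$ factors gives $s_d\ge R^dm^{1-h}\ge Rm^{-d}$.

Let $M$ be the $d\times e$ matrix whose columns are unit vectors along the first $e$ axes of $E$. For a set $I$ of $e$ rows, let $M_I$ be the corresponding square submatrix. By the Cauchy--Binet formula, the numbers $(\det M_I)^2$ sum to $1$. So $|\det M_I|\ge2^{-d}$ for some $I$. All singular values of this $M_I$ are at most $1$, and therefore each of them is at least $2^{-d}$.

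Let $\|y-o_I\|_\infty\le1$, so that $\|y-o_I\|_2\le d$. By the previous paragraph, the column space of $M$ contains a vector $v$ with $v_I=y-o_I$ and $\|v\|_2\le2^dd=R/2$. Since $s_e\ge R$, we have $v\in\frac12(E-o)$. Every vector $z$ with $\|z\|_\infty\le m^{-d}$ satisfies $\|z\|_2\le dm^{-d}\le s_d/2$, so it also lies in $\frac12(E-o)$. Hence $o+v+z\in E$, and $p=o+v$ is the required point. \qed
\end{proof}

For an integer $m\ge2$, put $\delta=m^{-d}/4$. The \emph{thin ruler} of order $m$ assigns
\[
\begin{array}{lll}
\text{to the symbol }1:\quad & [a-\delta,\ a+\delta], & 1\le a\le m-1,\\[2pt]
\text{to the symbol }0: & [a+2\delta,\ a+1-2\delta],\quad & 0\le a\le m-1,
\end{array}
\]
where $a$ is an integer. Its intervals are pairwise disjoint.

\begin{proposition}\label{prop:volume}
Let $T$ have blocking number $h$, and expand it along the thin ruler of order $m$. Every open convex set $K\subseteq(0,m)^d$ that meets at most one box has volume less than $\gamma m^{d-h}$. Consequently, every BSP of the expansion has size at least $m^h/\gamma$.
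\end{proposition}

\begin{proof}
Suppose that $\vol K\ge\gamma m^{d-h}$, and take $I$ and $o$ from Lemma~\ref{lem:convex}. The complement of $I$ has $h-1$ elements, so it does not block $T$. Hence some subcube has its set $P$ of coordinates fixed to $1$ contained in $I$.

Choose an integer vector $y\in\RR^I$ with $\|y-o_I\|_\infty\le1$, and let $p$ be the corresponding point. Move each coordinate of $p$ outside $P$ by at most $3\delta$, so that it is at distance more than $2\delta$ from every integer. The new point is still in $K$, and therefore in $(0,m)^d$. Its coordinates in $P$ are integers, so they are interior to intervals of the symbol $1$. All its other coordinates are interior to intervals of the symbol $0$. The point is thus interior to a box of the chosen subcube.

The set $P$ is not empty, and there are at least two choices for each entry of $y$. Two choices that differ in a coordinate of $P$ lead to different boxes. So $K$ meets two boxes, which proves the first claim.

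The leaves of a BSP, intersected with $(0,m)^d$, are open convex sets that cover this cube up to a set of measure zero. Comparing volumes proves the second claim. \qed
\end{proof}

The template of Example~\ref{ex:rods} has width $2$ and blocking number $3$, so we recover the bound $B_3(n)=\Omega(n^{3/2})$. In general the exponent obtained is the blocking number divided by the width. The next lemma, which we credited to \cite{Pabbaraju} above, makes this ratio large.

\begin{lemma}\label{lem:race}
For every $k\ge2$ there is a template on $k^2$ coordinates with width at most $6k$ and blocking number at least $k(k+1)/2$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the family of all subsets of $[k]$ of size $s=\lceil k/2\rceil$. Given permutations $\sigma_1,\dots,\sigma_k$ of $[k]$ and a set $S\in\mathcal S$, let $\rho_j(S)$ be the least $t$ with $\sigma_j(t)\in S$. We first show that the permutations can be chosen so that
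\begin{equation}\label{eq:race}
\rho_1(S)+\dots+\rho_k(S)\le5k\qquad\text{for all }S\in\mathcal S .
\end{equation}
Choose them independently and uniformly at random. For a fixed $S$ we have $\Pr[\rho_j(S)>t]\le2^{-t}$, and therefore
\[
\mathrm{E}\big[(3/2)^{\rho_j(S)}\big]\le1+\frac12\sum_{t\ge0}(3/4)^t=3 .
\]
By Markov's inequality, (\ref{eq:race}) fails for $S$ with probability at most $3^k(2/3)^{5k}$. There are at most $2^k$ sets $S$, and $2\cdot3\cdot(2/3)^5<1$. So a good choice exists, and we fix one.

The coordinates are the pairs in $[k]\times[k]$, and we call $\{i\}\times[k]$ the $i$-th row. For $i\in[k]$ and $S\in\mathcal S$, the subcube $C(i,S)$ fixes:
\begin{itemize}
\item the coordinates in $\{i\}\times S$ to $1$, and the rest of row $i$ to $0$;
\item for every $j\ne i$, the coordinates $(j,\sigma_i(t))$ with $1\le t\le\rho_j(S)$ to $0$.
\end{itemize}
By (\ref{eq:race}), it fixes at most $6k$ coordinates.

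Subcubes $C(i,S)$ and $C(i,S')$ with $S\ne S'$ disagree in row $i$. Now consider $C(i,S)$ and $C(j,S')$ with $i\ne j$. By symmetry we may assume $\rho_i(S')\le\rho_j(S)$. Then the coordinate $(j,\sigma_i(\rho_i(S')))$ is fixed to $0$ by the first subcube and to $1$ by the second. So the subcubes are pairwise disjoint.

Finally, a blocking set must contain at least $k-s+1$ coordinates of every row. Otherwise it would miss some $\{i\}\times S$. Since $k-s+1\ge(k+1)/2$, the bound on the blocking number follows. \qed
\end{proof}

\begin{theorem}\label{th:lower}
$B_d(n)=\Omega(n^{\sqrt d/12})$ for every fixed $d\ge4$. The bound holds even for pairwise disjoint closed boxes.
\end{theorem}

\begin{proof}
Put $k=\lfloor\sqrt d\rfloor$. Let $T$ be the template of Lemma~\ref{lem:race}, with $d-k^2$ further coordinates that are free in every subcube. For large $n$, expand $T$ along the thin ruler of order $m=\lfloor(n/|T|)^{1/(6k)}\rfloor$. By Proposition~\ref{prop:expansion}, we obtain at most $n$ pairwise disjoint boxes. By Proposition~\ref{prop:volume}, every BSP of them has size at least
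\[
m^{k(k+1)/2}/\gamma=\Omega\big(n^{(k+1)/12}\big).
\]
It remains to note that $k+1>\sqrt d$. \qed
\end{proof}

\subsection{Subdivisions and guillotine cuts}\label{sec:subdivisions}

A subdivision is itself a partition into $n$ convex sets, so a bound on the volume of single cells cannot give a superlinear result. We have to use the order in which the cuts are made.

\begin{definition}
Consider a game in which the coordinates of an unknown word of $\Sigma^d$ are queried one at a time, without repetition, and an adversary answers each query with a symbol. A function $f:\Sigma^d\to\{0,1\}$ is \emph{evasive} if the adversary can answer the first $d-1$ queries so that both values of $f$ are still possible.
\end{definition}

Let $\Sigma=\{0,\dots,q-1\}$. The \emph{uniform ruler} of order $m$ assigns to the symbol $s$ the intervals $[a+s/q,\ a+(s+1)/q]$, for the integers $0\le a\le m-1$.

\begin{proposition}\label{prop:evasive}
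Let $T$ be a complete template in $\Sigma^d$, and suppose that some evasive function is constant on each of its subcubes. Every guillotine BSP of the expansion of $T$ along the uniform ruler of order $m$ has size at least $(m/2)^d$.
\end{proposition}

\begin{proof}
Fix a guillotine BSP. Consider one of the $m^d$ open unit cubes $U=U_1\times\dots\times U_d$, where $U_c=(a_c,a_c+1)$. We show that $U$ contains a vertex of some leaf. Since a leaf has at most $2^d$ vertices, this is enough.

We walk down from the root while playing the game against the adversary. For every queried coordinate $c$ we choose a number $y_c\in U_c$ and put $V_c=\{y_c\}$. For the other coordinates we put $V_c=U_c$. The current cell will always contain $V=V_1\times\dots\times V_d$.

Suppose that the current cell is cut by $x_c=\tau$. If $c$ has not been queried and $\tau\in U_c$, we query $c$ and receive a symbol $s$. (If this is the $d$-th query, any symbol will do.) We choose $y_c\in U_c$ in the interior of an interval of $s$, and different from the position of every cut in the tree. In all cases we now have $\tau\notin V_c$, and we move to the child that contains $V$.

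Suppose that we reach a leaf after fewer than $d$ queries. Then the answers can be completed to two words with different values of the function. These words lie in different subcubes, so $V$ meets two different boxes. This is impossible in a leaf.

Hence every coordinate $c$ has been queried. The side of the leaf in direction $c$ contains $y_c\in U_c$. It does not contain the value $\tau\in U_c$ that caused the query. So it has an endpoint in $U_c$, and these $d$ endpoints give a vertex in $U$. \qed
\end{proof}

Suppose that such a template has $d'\le d$ coordinates and width at most $w$. Then
\begin{equation}\label{eq:S}
S_d(n)=\Omega\big(n^{d'/w}\big).
\end{equation}
For $d'=d$ this follows from Propositions~\ref{prop:expansion} and~\ref{prop:evasive}, with $m=\lfloor(n/|T|)^{1/w}\rfloor$. For $d'<d$, multiply every box by $[0,1]^{d-d'}$. A guillotine BSP of the product induces, on a generic $d'$-dimensional slice, a guillotine BSP of the original subdivision with no more leaves.

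\begin{example}\label{ex:iterated}
\emph{Iterated majority.} The function $f$ of Example~\ref{ex:maj} is evasive. The adversary answers $1$ to the first query. Up to renaming, the remaining function is $x_2\vee x_3\vee x_4$ or $x_1\vee(x_3\wedge x_4)$, and either one can be kept undecided until its last variable.

Now apply $f$ to four independent copies of $f$. The composed function is again evasive: the adversary keeps each copy undecided until its last variable, and then gives it the value required by the outer strategy. A complete template for it is obtained by taking an outer subcube and replacing each fixed coordinate by an inner subcube with the same value. After $t$ levels we have $4^t$ coordinates and width $3^t$. By (\ref{eq:S}),
\[
S_{16}(n)=\Omega(n^{16/9}),\qquad S_{64}(n)=\Omega(n^{64/27}).
\]
The first exponent already exceeds $(1+\sqrt5)/2$, and the second exceeds $2$.
\end{example}

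To come close to $\sqrt d$ we use large alphabets. The size of the alphabet affects only the constant in (\ref{eq:S}), so a single symbol can carry a long list of pointers at no cost.

\begin{lemma}\label{lem:notes}
For every $t\ge0$ there are a complete template $T_t$ on $4^t$ coordinates, of width at most $u_t=2^t(t+1)(t+4)/4$, and an evasive function $f_t$ that is constant on each of its subcubes.
\end{lemma}

\begin{proof}
The set of coordinates $D_0$ has one element, and $D_{t+1}=[2]\times[2]\times D_t$. So $D_{t+1}$ consists of two \emph{rows}, each made of two \emph{blocks}, and every block is a copy of $D_t$. The only \emph{zero set} of $D_0$ is $D_0$ itself. A zero set of $D_{t+1}$ is the union of a zero set of a block in the first row and a zero set of a block in the second row. Zero sets of $D_t$ have $2^t$ elements.

Every symbol of the alphabet $\Sigma_t$ will carry a \emph{bit}. A word is \emph{null} if all its bits on some zero set are $0$. Thus a word on $D_{t+1}$ is null exactly when each row has a null block.

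Put $a_t=2^t(t+2)/2$, and note that $a_t\le u_t$. We construct $\Sigma_t$, $T_t$ and $f_t$ by induction, with $f_t$ constant on every subcube of $T_t$, and with these properties.
\begin{enumerate}
\item[(a)] The subcubes on which $f_t=1$ fix at most $a_t$ coordinates. The others fix at most $u_t$.
\item[(b)] $f_t$ vanishes on null words.
\item[(c)] The adversary can answer all queries but the last so that one value of the last coordinate gives $f_t=1$, and another value makes the word null.
\end{enumerate}
Properties (b) and (c) imply that $f_t$ is evasive. For $t=0$, take $\Sigma_0=\{0,1\}$, let $f_0$ be the bit, and let $T_0$ consist of the two words.

\smallskip\noindent\emph{The function.}
A symbol of $\Sigma_{t+1}$ is a pair. Its first component is a symbol of $\Sigma_t$, which supplies its bit. Its second component is either blank or a \emph{note}, that is, a zero set of one of the four blocks.

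Let $x$ be a word on $D_{t+1}$. The first components in a block form a word over $\Sigma_t$. By the \emph{value} of the block we mean the value of $f_t$ on this word. Its \emph{support} is the set of coordinates fixed by the subcube of $T_t$ that contains this word.

A row is \emph{full} if both its blocks have value $1$. The \emph{note of a full row} is the first non-blank second component on the supports of its two blocks, in a fixed order of the coordinates. It may not exist. A row \emph{wins} if it is full, its note exists and lies in the other row, and all bits of $x$ on that note are $0$. We put $f_{t+1}(x)=1$ exactly when some row wins.

If a row wins, the other row has a null block, and by (b) it is not full. In particular, at most one row wins. If $x$ is null, no row is full, which proves (b) for $t+1$.

\smallskip\noindent\emph{The template.}
We associate with each word $x$ a set $J(x)$ of coordinates. We shall check that every word $x'$ agreeing with $x$ on $J(x)$ satisfies
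\begin{equation}\label{eq:J}
f_{t+1}(x')=f_{t+1}(x)\qquad\text{and}\qquad J(x')=J(x).
\end{equation}
Then the subcubes obtained by fixing $x$ on $J(x)$ are pairwise equal or disjoint, and they form the required complete template $T_{t+1}$.

If $f_{t+1}(x)=1$, let $J(x)$ consist of the two supports in the winning row, together with the note of that row. In $x'$, this row has the same supports and the same note, and it still wins. So (\ref{eq:J}) holds, and
\[
|J(x)|\le2a_t+2^t=a_{t+1}.
\]

If $f_{t+1}(x)=0$, we build $J(x)$ by a scan. To scan a row, we add the support of its first block and, if that block has value $1$, also the support of its second block. We scan the first row. If it is not full, we scan the second row. If the scan ends at a full row that has a note, we also add the coordinates of that note. A row contributes at most $a_t+u_t$ coordinates, so
\[
|J(x)|\le2(a_t+u_t)+2^t=u_{t+1}.
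\]
On $x'$ the scan proceeds in exactly the same way. If it finds no full row, then $f_{t+1}(x')=0$. If it finds a full row, that row fails to win in $x'$ for the same reason as in $x$. The other row cannot win either, since the row opposite a winning row is never full. This proves (\ref{eq:J}), and (a) follows.

\smallskip\noindent\emph{The adversary.}
Until the very last query, the adversary leaves all second components blank. In each block it follows the strategy of level $t$. When the last coordinate of a block is queried, it uses (c) as follows. If the other block of the same row still has an unqueried coordinate, it gives the block value $1$. Otherwise it makes the block null.

Let $c$ be the last coordinate of all, and let $\beta$ be its block. The other block in the row of $\beta$ has value $1$, and the other row contains a null block. By (c), some value of $c$ makes $\beta$ null, and then the whole word is null.

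Alternatively, choose the first component at $c$ so that $\beta$ has value $1$. Then $c$ belongs to the support of $\beta$, because a change at $c$ alone can make the value $0$. As the second component at $c$, choose a zero set of the null block in the other row on which all bits are $0$. This is the only non-blank second component, so it is the note of the row of $\beta$, and this row wins. This proves (c) for $t+1$. \qed
\end{proof}

\begin{theorem}\label{th:subdivisions}
For every fixed $d\ge4$ we have $S_d(n)=\Omega(n^{\beta})$, where
\[
\beta=\frac{8\sqrt d}{(8+\log_2d)^2}.
\]
\end{theorem}

\begin{proof}
Put $t=\lfloor\log_4d\rfloor$. By Lemma~\ref{lem:notes} and (\ref{eq:S}), we obtain the exponent
\[
\frac{4^t}{u_t}=\frac{2^{t+2}}{(t+1)(t+4)} .
\]
This is at least $\beta$, since $2^{t+1}>\sqrt d$ and $(t+1)(t+4)\le(8+\log_2d)^2/4$. \qed
\end{proof}

\section{Comparison with other models}\label{sec:comparison}

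\subsection{Boxes of lower dimension}

The bound $O(n^{d/(d-k)})$ of \cite{DMS} is tight for $k$-dimensional boxes that may intersect. Theorem~\ref{th:upper} shows that it is far from tight for disjoint ones, when $k$ is close to $d$ and $d$ is large.

\begin{corollary}
Let $d\ge3$, and consider $n$ pairwise disjoint closed axis-parallel boxes in $\RR^d$, of any dimensions. Recursive axis-parallel cuts can divide $\RR^d$ into at most $(2d+1)\,n^{2\sqrt d}$ open cells, each of which is either contained in a box or disjoint from all of them.
\end{corollary}

\begin{proof}
Enlarge the boxes slightly in all directions, so that they form a packing, and apply Theorem~\ref{th:upper}. Each leaf intersects at most one original box. Cutting successively along the at most $2d$ hyperplanes that bound this box divides the leaf into at most $2d+1$ cells of the required kind. \qed
\end{proof}

\subsection{Convex decompositions and simplices}

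Proposition~\ref{prop:volume} concerns single convex sets and makes no use of the tree. As with Chazelle's volume argument in $\RR^3$ \cite{Chazelle}, it therefore applies to arbitrary convex decompositions.

\begin{corollary}
For every fixed $d\ge4$ there are sets of at most $n$ pairwise disjoint boxes whose complement cannot be covered by fewer than $\Omega(n^{\sqrt d/12})$ of its convex subsets.
\end{corollary}

\begin{proof}
Take the boxes of Theorem~\ref{th:lower}, and let $h$ be the blocking number of the template. Every point of a box has some coordinate in an interval of the symbol $1$. So the boxes have total volume at most $2d\delta m^d\le m^d/2$. By Proposition~\ref{prop:volume}, a convex subset of the complement has volume less than $\gamma m^{d-h}$ inside $(0,m)^d$. Hence at least $m^h/(2\gamma)$ such sets are needed. \qed
\end{proof}

In the setting of \cite{PY90}, the objects are $(d-1)$-simplices with disjoint relative interiors, and no leaf may intersect an object.

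\begin{corollary}
In this setting, for every fixed $d\ge4$, some sets of at most $n$ simplices require $\Omega(n^{\sqrt d/12})$ leaves.
\end{corollary}

\begin{proof}
Triangulate the boundaries of the boxes of Theorem~\ref{th:lower}. This multiplies the number of objects by a constant. A leaf that avoids all the simplices is connected, so it meets at most one box. \qed
\end{proof}

\subsection{Regional and Kolam descriptions of pictures}

In $d$ dimensions there is one concatenation of pictures for each axis. A \emph{Kolam expression} builds a picture by these concatenations. We take as its operands arbitrary pictures filled with a single symbol. In the plane, regional rules generate more languages than Kolam rules \cite{PCC}. Yet a single regional picture with $n$ regions always has a Kolam expression with $O(n)$ operands, by \cite{PY92}. In high dimension the cost is much greater.

\begin{corollary}
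For $d\ge4$, every regional picture with $n$ regions has a Kolam expression with at most $n^{2\sqrt d}$ operands. Some regional pictures with at most $n$ regions require $\Omega(n^\beta)$ operands, with $\beta$ as in Theorem~\ref{th:subdivisions}.
\end{corollary}

\begin{proof}
Distinct regions have distinct labels, so each operand lies within one region. A Kolam expression is therefore a guillotine BSP of the regions with cuts at integer positions. The cuts of Theorem~\ref{th:upper} contain facets of regions, so they are of this kind. The subdivisions of Theorem~\ref{th:subdivisions} have rational coordinates, and after scaling they become regional pictures. \qed
\end{proof}

\section{Summary}\label{sec:summary}

The table collects the bounds on the exponent of $n$, for large fixed $d$.

\begin{center}
\renewcommand{\arraystretch}{1.35}
\setlength{\tabcolsep}{4pt}
\small
\begin{tabular}{|l|l|cc|cc|}
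\hline
 & & \multicolumn{2}{c|}{earlier} & \multicolumn{2}{c|}{this paper}\\
objects & cuts & lower & upper & lower & upper\\
\hline
disjoint boxes & any, or guillotine & $<2$ & linear in $d$ & $\sqrt d/12$ & $2\sqrt d$\\
subdivisions & guillotine & $\to\frac{1+\sqrt5}{2}$ & $(d+1)/3$ & $\Omega(\sqrt d/\log^2d)$ & $2\sqrt d$\\
$(d-1)$-simplices & any & $2$ & $d-1$ & $\sqrt d/12$ & --\\
\hline
\end{tabular}
\end{center}

\subsection*{Disjoint boxes}

Theorems~\ref{th:upper} and~\ref{th:lower} show that $B_d(n)$ and $G_d(n)$ are both $n^{\Theta(\sqrt d)}$ for large $n$. So the order of growth of the exponent is settled, and oblique cuts can improve the worst-case exponent by at most a constant factor. We have not optimized the constants, and we do not determine the exact exponent in any particular dimension $d\ge4$.

\subsection*{Subdivisions}

The upper bound improves on that of \cite{HST} for every $d\ge34$. The lower bound of Example~\ref{ex:iterated} passes the limit of their exponents at $d=16$. A factor $O(\log^2d)$ remains between the exponents of Theorems~\ref{th:upper} and~\ref{th:subdivisions}. Our lower bound for subdivisions is proved only for guillotine cuts.

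\subsection*{Simplices}

The exponent is unbounded here as well. Lemma~\ref{lem:cut} depends on having only $d$ directions of separation, and we do not know whether an upper bound $n^{O(\sqrt d)}$ holds for arbitrary disjoint simplices.

\begin{thebibliography}{99}

\bibitem{AKK}
A.~Ambainis, M.~Kokainis, and R.~Kothari.
\newblock Nearly optimal separations between communication (or query) complexity and partitions.
\newblock In {\em Proc.\ 31st Conference on Computational Complexity}, 2016.

\bibitem{BBGJK}
K.~Balodis, S.~Ben-David, M.~G\"o\"os, S.~Jain, and R.~Kothari.
\newblock Unambiguous DNFs and Alon--Saks--Seymour.
\newblock In {\em Proc.\ 62nd Symposium on Foundations of Computer Science}, 2021.

\bibitem{BKKK}
M.~de~Berg, D.~Kar, A.~Khan, and R.~Kundu.
\newblock On linear-size guillotine-separable subsets of fat convex objects, disks, and squares.
\newblock arXiv:2607.24147, 2026.

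\bibitem{CRTV}
A.~Callard, A.~Romashchenko, V.~Terrier, and P.~Vanier.
\newblock Recognizable picture languages: Separating UREC from coUREC via communication complexity.
\newblock arXiv:2609.26047, 2026.

\bibitem{Chazelle}
B.~Chazelle.
\newblock Convex partitions of polyhedra: A lower bound and worst-case optimal algorithm.
\newblock {\em SIAM Journal on Computing}, 13(3):488--507, 1984.

\bibitem{DMS}
A.~Dumitrescu, J.~S.~B. Mitchell, and M.~Sharir.
\newblock Binary space partitions for axis-parallel segments, rectangles, and hyperrectangles.
\newblock {\em Discrete \& Computational Geometry}, 31(2):207--227, 2004.

\bibitem{GRR}
R.~Gajjala, R.~Raman, and S.~Ray.
\newblock Guillotine cuts for rectangle packings and independent sets.
\newblock arXiv:2612.06102, 2026.

\bibitem{GPW}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
\newblock Deterministic communication vs.\ partition number.
\newblock {\em SIAM Journal on Computing}, 47(6):2435--2450, 2018.

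\bibitem{HST}
J.~Hershberger, S.~Suri, and C.~D. T\'oth.
\newblock Binary space partitions of orthogonal subdivisions.
\newblock {\em SIAM Journal on Computing}, 34(6):1380--1397, 2005.

\bibitem{John}
F.~John.
\newblock Extremum problems with inequalities as subsidiary conditions.
\newblock In {\em Studies and Essays Presented to R.~Courant on his 60th Birthday}, pages 187--204. Interscience, 1948.

\bibitem{Pabbaraju}
C.~Pabbaraju.
\newblock Optimal unambiguous DNFs and Alon--Saks--Seymour.
\newblock Preprint, 2026.

\bibitem{PY90}
M.~S. Paterson and F.~F. Yao.
\newblock Efficient binary space partitions for hidden-surface removal and solid modeling.
\newblock {\em Discrete \& Computational Geometry}, 5:485--503, 1990.

\bibitem{PY92}
M.~S. Paterson and F.~F. Yao.
\newblock Optimal binary space partitions for orthogonal objects.
\newblock {\em Journal of Algorithms}, 13(1):99--113, 1992.

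\bibitem{PCC}
M.~Pradella, A.~Cherubini, and S.~Crespi~Reghizzi.
\newblock A unifying approach to picture grammars.
\newblock {\em Information and Computation}, 209(9):1246--1267, 2011.

\bibitem{Savicky}
P.~Savick\'y.
\newblock On determinism versus unambiguous nondeterminism for decision trees.
\newblock ECCC Technical Report TR02-009, 2002.

\bibitem{SW}
W.~D. Smith and N.~C. Wormald.
\newblock Geometric separator theorems and applications.
\newblock In {\em Proc.\ 39th Symposium on Foundations of Computer Science}, pages 232--243, 1998.

\bibitem{Toth}
C.~D. T\'oth.
\newblock Binary space partitions: Recent developments.
\newblock In {\em Combinatorial and Computational Geometry}, volume~52 of {\em MSRI Publications}. Cambridge University Press, 2005.

\end{thebibliography}

\end{document}
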